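\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\KK}{\mathbb K}
\newcommand{\A}{\mathscr A}
\newcommand{\F}{\mathscr F}
\newcommand{\K}{\mathscr K}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}

\title{An Ax--Schanuel theorem for Mahler functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 39A06, 11J81; Secondary 11J91, 12H05.}

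\begin{document}

\begin{abstract}
We prove the Ax--Schanuel inequality, with derivatives, for Mahler functions evaluated at two arbitrary analytic arguments. It is deduced from the following sharp statement. Let $\F$ be the field of quotients of power series with algebraic coefficients of polynomial arithmetic growth; this field contains the Mahler functions of all bases and the classical quasimodular forms. If $f_1,\ldots,f_t$ are algebraically independent $p$-Mahler functions and $h$ is a nonconstant analytic germ, then $h,f_1(h),\ldots,f_t(h)$ generate an extension of $\F$ of transcendence degree at least $t$, unless $h$ is a root of unity times a rational power of the variable. It follows that composites and compositional inverses of irrational Mahler functions are differentially transcendental over the field of all Mahler functions. It also follows that a Schanuel-type inequality holds for the values of Mahler functions at any two multiplicatively independent complex numbers lying outside a countable set. The proof is Diophantine.
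\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

This article is concerned with the algebraic relations that Mahler functions can satisfy when their arguments are allowed to be arbitrary analytic functions. The model for our results is the functional form of Schanuel's conjecture, proved by J.~Ax in \cite{Ax71}, which we recall first.

\begin{theo}[J.~Ax]\label{theo:Ax}
Let $x_1,\ldots,x_n$ be holomorphic functions on a connected complex manifold, linearly independent over $\mathbb Q$ modulo constants. Then
$$
\trdeg_{\C}\C(x_1,\ldots,x_n,e^{x_1},\ldots,e^{x_n})\geq n+\rank(dx_1,\ldots,dx_n).
$$
\end{theo}

On a curve, for instance, the $2n$ functions above satisfy at most $n-1$ independent relations. This is the number that can be forced by solving $n-1$ equations in $n$ unknowns. Statements of this shape are called Ax--Schanuel theorems. A well-known example, which includes derivatives, is the theorem of J.~Pila and J.~Tsimerman on the modular function \cite{PT16}.

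Let us turn to Mahler functions. Given an integer $p\geq2$, a \emph{$p$-Mahler function} is a series $f\in\Qbar[[z]]$ such that
$$
a_0(z)f(z)+a_1(z)f(z^p)+\cdots+a_d(z)f(z^{p^d})=0
$$
for some $a_0,\ldots,a_d\in\Qbar[z]$, not all zero. A \emph{Mahler function} is a $p$-Mahler function for some base $p$. Such a series is meromorphic in the open unit disc $\DD$, and its derivative is again $p$-Mahler. The generating series of automatic sequences are the standard examples.

Much is known about the relations between Mahler functions of one and the same argument. B.~Adamczewski, T.~Dreyfus and C.~Hardouin proved that an irrational Mahler function is differentially transcendental over $\C(z)$ \cite{ADH21}. Together with M.~Wibmer, they showed that irrational Mahler functions in two multiplicatively independent bases are algebraically independent \cite{ADHW24}. This extends the Cobham-type theorem of B.~Adamczewski and J.~P.~Bell \cite{AB17}, reproved by R.~Sch\"afke and M.~Singer \cite{SS19}. On the arithmetic side, B.~Adamczewski and C.~Faverjon have shown that values at pairwise multiplicatively independent \emph{algebraic} points generate linearly disjoint algebras \cite{AF26a,AF26b}. By specialization, this gives information on arguments that are algebraic functions of one another. Ax--Schanuel questions for B\"ottcher coordinates, which satisfy nonlinear equations of Mahler type, are studied by S.~Saleh in \cite{Sal26}.

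We know of no earlier general result for linear Mahler equations in which the arguments are related transcendentally. The usual tools do not seem to apply. There is no differential equation to exploit, and the Mahler operators attached to two unrelated arguments do not commute. We use instead the arithmetic of the Taylor coefficients.

\subsection{Moderate series}

The height gap theorem of B.~Adamczewski, J.~P.~Bell and D.~Smertnig \cite{ABS23} sorts Mahler functions into five classes according to the growth of their coefficients. C.~Faverjon and J.~Roques \cite{FR25} proved a purity theorem for the three largest pieces of the resulting filtration. The third piece is defined by a logarithmic bound for the height. We will need a uniform version of that condition, for series that are not assumed to satisfy any functional equation.

We say that a finite family of algebraic numbers has \emph{size at most $H$} if there is a positive integer $\Delta\leq H$ whose products with these numbers are algebraic integers, all of whose conjugates have modulus at most $H$.

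\begin{defi}\label{defi:moderate}
A series $\sum_{n\geq0}a_nx^n$ is \emph{moderate} if its coefficients lie in a number field and there is $C>0$ such that, for all $M\geq2$, the family $(a_0,\ldots,a_M)$ has size at most $M^C$. We let $\A$ be the ring of moderate series and $\F$ its field of fractions.
\end{defi}

The ring $\A$ is stable under $d/dx$ and consists of holomorphic functions on $\DD$. It contains every series with polynomially bounded integer coefficients. In particular, $\F$ is uncountable and contains the Eisenstein series $E_2,E_4,E_6$, the theta series and the modular invariant. It also contains all Mahler functions, whatever their base (Lemma~\ref{lem:quotient}). We let $\C\F$ be the field generated by $\C$ and $\F$.

\subsection{The main theorems}

By a \emph{germ} we mean a nonconstant holomorphic map $h:\Omega\to\DD$, where $\Omega$ is an open disc contained in $\DD$, with coordinate $x$. Transcendence degrees are computed in the field of meromorphic functions on $\Omega$; they do not change when $\Omega$ is shrunk. We say that $h$ is \emph{monomial} if $h^a=x^b$ for some positive integers $a,b$.

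\begin{theo}\label{theo:main}
Let $f_1,\ldots,f_t$ be $p$-Mahler functions that are algebraically independent over $\Qbar(z)$, and let $h$ be a germ that is not monomial. Then
$$
\trdeg_{\F}\F\big(h,f_1(h),\ldots,f_t(h)\big)\geq t.
$$
\end{theo}

One relation between these $t+1$ functions can always be arranged, by using it to define $h$. Theorem~\ref{theo:main} says that a second one is impossible. Neither the bound nor the exception can be improved; see Section~\ref{sec:final}.

We say that $f_1,\ldots,f_t$ are \emph{differentially independent} if these series and all their derivatives are algebraically independent over $\C(z)$. By \cite{ADH21}, any single irrational Mahler function is such a family; larger examples are given in \cite{DHR18}. For these families we may allow arbitrary complex constants.

\begin{theo}\label{theo:derivatives}
Let $f_1,\ldots,f_t$ be differentially independent $p$-Mahler functions, and let $h$ be a germ that is not monomial. Then, for all $r\geq0$,
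$$
\trdeg_{\C\F}\C\F\big(h,\ f_i^{(j)}(h)\ :\ 1\leq i\leq t,\ 0\leq j\leq r\big)\geq t(r+1).
$$
\end{theo}

We can now state the counterpart of Theorem~\ref{theo:Ax}.

\begin{theo}[Ax--Schanuel]\label{theo:AS}
Let $x_1,\ldots,x_n$ be nonconstant holomorphic functions on a connected complex manifold, with values in $\DD$ and pairwise multiplicatively independent. Assume that $\rank(dx_1,\ldots,dx_n)\geq n-1$, which is automatic when $n=2$. For each $i$, let $f_{i,1},\ldots,f_{i,t_i}$ be differentially independent $p_i$-Mahler functions. Then, for all $r\geq0$, the functions
$$
x_i,\quad f_{i,l}^{(j)}(x_i)\qquad(1\leq i\leq n,\ 1\leq l\leq t_i,\ 0\leq j\leq r)
$$
generate an extension of $\C$ of transcendence degree at least
$$
(r+1)(t_1+\cdots+t_n)+\rank(dx_1,\ldots,dx_n).
$$
\end{theo}

\begin{rem}
(i) No assumption is made on the bases $p_i$, on the orders of the equations or on their singularities.

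(ii) When $n=2$, the excluded case is $x_1^a=x_2^b$. All the functions are then Mahler functions of a single argument, which is the situation of \cite{ADHW24} and \cite{AF26b}.

(iii) Theorem~\ref{theo:AS} settles the case of two arguments. It does not cover three or more arguments on a curve, and we leave that case open.
\end{rem}

\subsection{Two applications}

The first application concerns changes of variable.

\begin{coro}\label{coro:composition}
Let $f$ be an irrational Mahler function.
\begin{enumerate}[label=\rm(\roman*)]
\item If a germ $h$ is not monomial and is differentially algebraic over $\C\F$, then $f\circ h$ is differentially transcendental over $\C\F$.
\item If $f(0)=0$ and $f'(0)\neq0$, then the compositional inverse of $f$ is differentially transcendental over $\C\F$.
\end{enumerate}
\end{coro}

Assertion (i) applies to $h=x/(1+x)$, to $h=e^x-1$, and to any irrational Mahler function $h$ vanishing at $0$. Thus the composite of two irrational Mahler functions is never a Mahler function. It does not even satisfy an algebraic differential equation whose coefficients are Mahler functions of arbitrary bases or elements of $\C[E_2,E_4,E_6]$.

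The second application concerns values at transcendental points. The case of one such point was studied by M.~Amou \cite{Amo91} and P.~Philippon \cite{Phi98}. For two points we obtain the following.

\begin{coro}\label{coro:values}
Let $f_1,\ldots,f_t$ be $p$-Mahler functions and $g_1,\ldots,g_{t'}$ be $p'$-Mahler functions, each of the two families being algebraically independent over $\Qbar(z)$. There is a countable set $\Sigma\subset\DD$ such that, for all multiplicatively independent $\alpha,\beta\in\DD\setminus\Sigma$,
$$
\trdeg_{\mathbb Q}\mathbb Q\big(\alpha,\beta,g_1(\alpha),\ldots,g_{t'}(\alpha),f_1(\beta),\ldots,f_t(\beta)\big)\geq t+t'+1.
$$
\end{coro}

\subsection{Organization of the paper}
Section~\ref{sec:moderate} gathers what we need about moderate series and Mahler systems. The proof of Theorem~\ref{theo:main} is outlined in Section~\ref{sec:sketch}. Its main ingredient, an auxiliary series in two variables, is constructed in Section~\ref{sec:aux}, and the proof is completed in Section~\ref{sec:proof}. Theorems~\ref{theo:derivatives} and~\ref{theo:AS} and the two corollaries are derived in Section~\ref{sec:consequences}. Section~\ref{sec:final} discusses the sharpness and the limits of our results.

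\section{Moderate series and Mahler systems}\label{sec:moderate}

\subsection{Elementary estimates}

If a nonzero element $e$ of a number field $\KK\subset\C$ belongs to a family of size at most $H$, then taking a norm gives Liouville's inequality
\begin{equation}\label{eq:Liouville}
|e|\geq H^{-[\KK:\mathbb Q]}.
\end{equation}

\begin{lem}\label{lem:products}
Let $S$ be a finite subset of $\A$. There is $C>0$ with the following property. For all $\Gamma\geq1$ and $M\geq2$, the coefficients of order at most $M$ of all products of at most $\Gamma$ elements of $S$ form a family of size at most $M^{C\Gamma}$. Moreover, each such product is bounded on $\DD$ by $(2/(1-|x|))^{C\Gamma}$.
\end{lem}

\begin{proof}
Let $\Delta\leq M^{O(1)}$ be a common denominator for the coefficients of order at most $M$ of the elements of $S$. Then $\Delta^\Gamma$ is a common denominator for the family under consideration. Each member of this family is a sum of at most $(M+1)^\Gamma$ products of at most $\Gamma$ such coefficients, whence the first assertion. The second one holds because the coefficients of a moderate series grow at most polynomially.
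\end{proof}

\subsection{Mahler functions are quotients of moderate series}

The next lemma is a form of the factorization theorem of P.~Dumas \cite{Dum93}; see also \cite{ABS23}. We include the short proof.

\begin{lem}\label{lem:quotient}
Let $f_1,\ldots,f_t$ be $p$-Mahler functions such that $1,f_1,\ldots,f_t$ are linearly independent over $\Qbar(z)$. There exist $p$-Mahler functions $f_{t+1},\ldots,f_m$ and a series $F_0$ with $F_0(0)=1$ such that the column vector
$$
F=(F_0,F_0f_1,\ldots,F_0f_m)
$$
has moderate entries and satisfies $F(z)=B(z)F(z^p)$ for some $B\in\GL_{m+1}(\Qbar(z))$. In particular, every Mahler function belongs to $\F$.
\end{lem}

\begin{proof}
The $\Qbar(z)$-vector space spanned by $1$ and the series $f_i(z^{p^j})$ has finite dimension. Complete $1,f_1,\ldots,f_t$ into a basis $G=(1,f_1,\ldots,f_m)$ of this space by means of such series. We have $G(z^p)=A_0(z)G(z)$ for some matrix $A_0$ over $\Qbar(z)$. If $A_0$ were singular, the entries of $G(z^p)$ would satisfy a nontrivial linear relation over $\Qbar[z]$. Sorting the exponents modulo $p$ would then give one between the entries of $G$. So $A_0$ is invertible.

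Write $A_0^{-1}=z^{-e}b(z)^{-1}B_0(z)$, where $e\geq0$, where $b$ is a polynomial with $b(0)=1$, and where $B_0=\sum_l\beta_lz^l$ is a polynomial matrix. Set $F_0=\prod_{j\geq0}b(z^{p^j})$ and $F=F_0G$. Then $z^eF(z)=B_0(z)F(z^p)$, so the coefficients of $F=\sum_nc_nz^n$ satisfy
$$
c_n=\sum_j\beta_{n+e-pj}\,c_j .
$$
This sum has a bounded number of terms, and they all have $j\leq2n/3$ as soon as $n\geq3e$. By induction, each entry of $c_n$ is the value, at a fixed tuple of algebraic numbers, of an integer polynomial of degree $O(\log(n+2))$ whose coefficients have absolute values summing to at most $(n+2)^{O(1)}$. Hence the entries of $F$ are moderate.
\end{proof}

\subsection{A zero estimate}

The only nonelementary ingredient in the proof of Theorem~\ref{theo:main} is the linear case of the multiplicity estimate of Ku.~Nishioka.

\begin{theo}[{\cite[Theorem~4.3]{Nis96}}]\label{theo:Nishioka}
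Let $F\in\C[[z]]^{m+1}$ satisfy $F(z^p)=A(z)F(z)$ with $A\in\GL_{m+1}(\C(z))$. There is $C>0$ with the following property. Let $N\geq D\geq1$, and let $R\in\C[z,X_0,\ldots,X_m]$ have degree at most $N$ in $z$ and total degree at most $D$ in the $X_i$. Then $R(z,F(z))$ is either zero or of order at most $CND^{m+1}$ at $z=0$.
\end{theo}

\section{Sketch of the proof of Theorem~\ref{theo:main}}\label{sec:sketch}

Let $L$ be a power of $p$ and let $\mu_L$ be the group of $L$th roots of unity. For $\zeta\in\mu_L$, both $F(y)$ and $F(\zeta y)$ are linear transforms of $F(y^L)$, hence of each other. Consequently, if $F$ satisfies too many relations along the graph $y=h(x)$, then it also does along each of the $L$ rotated graphs $y=\zeta h(x)$. The degrees of these relations in the entries of $F$ do not grow with $L$.

Suppose that the theorem fails. We proceed in two stages.
\begin{enumerate}[label=(\roman*)]
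\item Using Siegel's lemma, we build a nonzero series $E(x,y)$, of degree $D$ in the entries of $F(y)$, that is extremely small on $L\approx D^{3/2}$ rotated graphs. Because the series involved are moderate, the relevant coefficients of $E$ have logarithmic size only $O(D\log D)$.
\item We pass to monomial coordinates $(u,w)$ in which the graph of $h$ crosses $|u|=1$. Over every point of this circle, the rotated graphs provide $\gg L$ approximate zeros of $w\mapsto E$. A Schwarz lemma then bounds the leading coefficients of $E$ by $e^{-cL}$, against Liouville's inequality.
\end{enumerate}
The graphs $y=\gamma x^\varrho$ with $|\gamma|=1$ admit no such coordinates and are treated separately. This is where roots of unity appear.

Comparing the number of zeros of an auxiliary series of slow growth with its leading coefficient is an idea from the proof of the Mahler--Manin conjecture \cite{BDGP96}. It is also central to the work of Yu.~Nesterenko \cite{Nes96} and to Philippon's theory of $K$-functions \cite{Phi98}. What is specific to our argument is the use of rotated graphs, together with the circle $|u|=1$, to carry it out in two variables.

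\section{The auxiliary series}\label{sec:aux}

In this section and the next one, $f_1,\ldots,f_t$ and $h$ are as in Theorem~\ref{theo:main}, and $f_{t+1},\ldots,f_m$, $F$ and $B$ are given by Lemma~\ref{lem:quotient}. After renumbering $f_{t+1},\ldots,f_m$, we may assume that $f_1,\ldots,f_\tau$ is a transcendence basis of $\Qbar(z,f_1,\ldots,f_m)$ over $\Qbar(z)$, for some $\tau\geq t$. We set
$$
v=\trdeg_\F\F\big(h,f_1(h),\ldots,f_m(h)\big).
$$
We assume that the conclusion of Theorem~\ref{theo:main} is false. Then $v\leq(t-1)+(\tau-t)$, that is,
\begin{equation}\label{eq:defect}
v\leq\tau-1 .
\end{equation}

Let $D$ be a large integer. We let $L=p^k$ be the least power of $p$ with $L\geq D^{3/2}$, and we set
$$
N=DL,\qquad M=ND^{m+2},\qquad U=M\lceil\log D\rceil .
$$
All these parameters are bounded by a fixed power of $D$. Implied constants, as well as the positive constants $c,c_1,c_2,\ldots$, never depend on $D$.

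\begin{prop}\label{prop:aux}
After shrinking $\Omega$, we can arrange that $h$ is holomorphic near $\overline\Omega$, that $|x|$ and $|h(x)|$ stay in a compact subinterval of $(0,1)$ on $\overline\Omega$, and that the following holds. There are a number field $\KK$ and a constant $c>0$ such that, for every large $D$, some series $E=\sum e_{i,j}x^iy^j\in\KK[[x,y]]$, convergent on $\DD^2$, has these properties.
\begin{enumerate}[label=\rm(E\arabic*)]
\item\label{E1} We have $e_{i,j}\neq0$ for some $i,j$ with $i+j\leq2M$.
\item\label{E2} The family $(e_{i,j})_{i+j\leq U}$ has size at most $e^{O(D\log D)}$. Moreover, $|E(x,y)|\leq e^{O(D\log D)}$ whenever $|x|,|y|\leq1-1/M$.
\item\label{E3} We have $|E(x,\zeta h(x))|\leq e^{-cU}$ for all $x\in\Omega$ and $\zeta\in\mu_L$.
\item\label{E4} Suppose that $h=\gamma(x^{1/a})^b$ for some positive integers $a,b$, some branch of $x^{1/a}$ and some $\gamma$ of modulus $1$. Then, for all $\zeta\in\mu_L$, the series $E(s^a,\zeta\gamma s^b)$ has order at least $U/2$ at $s=0$.
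\end{enumerate}
\end{prop}

We look for $E$ in the form
$$
E(x,y)=P(x,y,F(y)),
$$
where $P\in\Z[x,y,X_0,\ldots,X_\tau]$ has degree less than $M$ in $x$, has degree less than $N$ in $y$, and is homogeneous of degree $D$ in the $X_i$. We regard $P$ as a polynomial in $x$, $y$ and $X=(X_0,\ldots,X_m)$. The number of unknown coefficients is
\begin{equation}\label{eq:unknowns}
n_1=MN\binom{D+\tau}{\tau}\gg MND^\tau .
\end{equation}
The construction takes four steps.

\subsection{Step 1: from the rotated graphs to the graph of $h$}

Let $A=B^{-1}$. Choose a nonzero polynomial $q$ such that $q$ and the entries of $qA$ and $qB$ are polynomials with algebraic integer coefficients. Set $q_k(y)=\prod_{j<k}q(y^{p^j})$ and
\begin{align*}
\widetilde B_k(y)&=q_k(y)\,B(y)B(y^p)\cdots B(y^{p^{k-1}}),\\
\widetilde A_k(y)&=q_k(y)\,A(y^{p^{k-1}})\cdots A(y^p)A(y).
\end{align*}
The entries of these two matrices are polynomials of degree $O(L)$ with algebraic integer coefficients. For each entry and each of its conjugates, the moduli of the coefficients sum to at most $e^{O(k)}$. Iterating the Mahler system gives
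\begin{equation}\label{eq:iterate}
q_k(y)F(y)=\widetilde B_k(y)F(y^L),\qquad q_k(y)F(y^L)=\widetilde A_k(y)F(y).
\end{equation}
Sorting the powers of $y$ modulo $L$, we define polynomials $P_l$ and $R_l$, for $0\leq l<L$, by
\begin{align*}
P\big(x,y,\widetilde B_k(y)X\big)&=\sum_{l=0}^{L-1}y^lP_l(x,y^L,X),\\
R_l(x,y,X)&=P_l\big(x,y^L,\widetilde A_k(y)X\big).
\end{align*}
Each $R_l$ is homogeneous of degree $D$ in $X$. It has degree less than $M$ in $x$, and degree at most $C_1N$ in $y$ for some fixed integer $C_1$. Its coefficients are linear forms in those of $P$, and the coefficients of these forms are algebraic integers of size $e^{O(D\log D)}$.

Let $\zeta\in\mu_L$. We apply the first identity of \eqref{eq:iterate} at $\zeta y$ and the second one at $y$. By homogeneity,
\begin{equation}\label{eq:rotation}
\big(q_k(\zeta y)q_k(y)\big)^DE(x,\zeta y)
=F_0(y)^D\sum_{l=0}^{L-1}(\zeta y)^lR_l\big(x,y,1,f_1(y),\ldots,f_m(y)\big).
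\end{equation}
It will therefore be enough to make the $L$ functions
$$
\mathcal R_l=R_l\big(x,h,1,f_1(h),\ldots,f_m(h)\big)
$$
small on $\Omega$.

\subsection{Step 2: using the algebraic relations}

Write $\mathcal B=\A[h,f_1(h),\ldots,f_m(h)]$. Let $\Psi$ be the set of monomials $h^nf_1(h)^{\lambda_1}\cdots f_m(h)^{\lambda_m}$ with $n\leq C_1N$ and $\lambda_1+\cdots+\lambda_m\leq D$.

\begin{lem}\label{lem:reduction}
There are a finite set $S\subset\A$ and nonzero elements $d,d_0$ of $\mathcal B$, all independent of $D$, with the following property. For every $D$, there exist an integer $\Gamma$ with $D\leq\Gamma\ll N$ and a family $\NN$ of monomials of degree $O(N)$ in $h,f_1(h),\ldots,f_m(h)$ such that
\begin{equation}\label{eq:count}
\Gamma\cdot\#\NN\ll ND^v
\end{equation}
and such that, setting $\Xi=d^Dd_0^{C_1N}$, every $\psi\in\Psi$ satisfies
$$
\Xi\,\psi=\sum_{\nu\in\NN}c_{\psi,\nu}\,\nu .
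$$
Here each $c_{\psi,\nu}\in\A$ is a $\Z$-linear combination of products of at most $\Gamma$ elements of $S$, and the absolute values of the coefficients of this combination sum to at most $e^{O(\Gamma)}$.
\end{lem}

\begin{proof}
Extract from $h,f_1(h),\ldots,f_m(h)$ a transcendence basis $T$ over $\F$. It has $v$ elements, and we choose it to contain $h$ if $h$ is transcendental over $\F$. There are an integer $e\geq1$ and a nonzero $d\in\A[T]$ such that each $g=f_i(h)$ satisfies an equation
$$
d\,g^e=\sum_{j<e}a_{g,j}\,g^j,\qquad a_{g,j}\in\A[T].
$$
Call a monomial in $f_1(h),\ldots,f_m(h)$ \emph{reduced} if all its exponents are less than $e$. The product of a reduced monomial by $d$, or by some $d\,f_i(h)$, is a linear combination of reduced monomials with coefficients in a fixed finite subset of $\A[T]$. Performing $D$ such multiplications, we write
$$
d^Df_1(h)^{\lambda_1}\cdots f_m(h)^{\lambda_m}
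$$
as a linear combination of products $T^\kappa\omega$, where $\omega$ is reduced and $T^\kappa$ is a monomial of degree $O(D)$ in $T$. The coefficients have the form required in the statement, with $\Gamma=D$. It remains to multiply by $h^n$.

Suppose that $h\in T$. We take $d_0=1$ and $\Gamma=D$. The resulting products $T^\kappa\omega$ have degree $O(N)$ in the element $h$ of $T$ and degree $O(D)$ in the other $v-1$ elements. Their number is $O(ND^{v-1})$, so \eqref{eq:count} holds.

Otherwise $h$ is algebraic over $\F$. It then satisfies an equation $d_0h^{e'}=\sum_{j<e'}a_jh^j$ with $d_0,a_j\in\A$ and $d_0\neq0$. The same process writes $d_0^{C_1N}h^n$ as a linear combination of $1,h,\ldots,h^{e'-1}$. We take $\Gamma=D+C_1N$, and we let $\NN$ consist of the products $h^jT^\kappa\omega$ with $j<e'$. Their number is $O(D^v)$, and \eqref{eq:count} holds again.
\end{proof}

We now fix a number field $\KK$ containing the coefficients of $F$, $q$, $qA$, $qB$ and of the elements of $S$. We also shrink $\Omega$ once and for all. We require that $h$ be holomorphic near $\overline\Omega\subset\DD$ and that, on $\overline\Omega$:
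\begin{itemize}
\item $|h|<1$, and none of $x$, $h$, $F_0(h)$, $d$, $d_0$ has a zero or a pole;
\item for every $j\geq0$, the number $|h|^{p^j}$ is never the modulus of a root of $q$.
\end{itemize}
The second requirement can be met because $|h|$ is not constant and the forbidden moduli do not accumulate in $(0,1)$. It implies that $|q((\zeta h)^{p^j})|\geq e^{-O(p^j)}$, uniformly in $j$ and in $\zeta$ of modulus $1$. Thus, on $\Omega$ and for all $\zeta\in\mu_L$ and $\nu\in\NN$,
\begin{equation}\label{eq:crude}
|q_k(\zeta h)|^D\geq e^{-O(N)},\qquad|\Xi|\geq e^{-O(N)},\qquad|\nu|\leq e^{O(N)} .
\end{equation}

\subsection{Step 3: Siegel's lemma}

By Lemma~\ref{lem:reduction}, we can write
\begin{equation}\label{eq:G}
\Xi\,\mathcal R_l=\sum_{\nu\in\NN}G_{l,\nu}(x)\,\nu ,
\end{equation}
where the series $G_{l,\nu}\in\A$ depend linearly on the coefficients of $P$. We impose the conditions
\begin{equation}\label{eq:conditions}
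G_{l,\nu}(x)\equiv0\pmod{x^U}\qquad(0\leq l<L,\ \nu\in\NN).
\end{equation}
By Step~1 and Lemma~\ref{lem:products}, these are linear equations over $\KK$ whose coefficients form a family of size $e^{O(\Gamma\log D)}$. Let us clear denominators and use an integral basis of $\KK$. We obtain
$$
n_2\ll LU\cdot\#\NN
$$
linear equations over $\Z$, with coefficients bounded by $e^{O(\Gamma\log D)}$. From \eqref{eq:unknowns}, \eqref{eq:count} and \eqref{eq:defect} we get
$$
\frac{n_2}{n_1}\,\Gamma\ll\frac{LU\cdot ND^v}{MND^\tau}\ll\frac{L\log D}{D}\ll D^{1/2}\log D .
$$
Since $\Gamma\geq D$, the ratio $n_2/n_1$ tends to $0$.

Siegel's lemma \cite[Lemma~2.9.1]{BG06} states that a system of $n_2<n_1$ homogeneous linear equations in $n_1$ unknowns, with integer coefficients bounded by $H\geq1$, has a nonzero integer solution bounded by $(n_1H)^{n_2/(n_1-n_2)}$. So, for large $D$, there is a nonzero $P$ satisfying \eqref{eq:conditions} whose coefficients are bounded by
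\begin{equation}\label{eq:heightP}
e^{O(D^{1/2}\log^2D)}\leq e^D .
\end{equation}

\subsection{Step 4: end of the proof of Proposition~\ref{prop:aux}}

Write $E=\sum_{i<M}x^iE_i(y)$. Since $P\neq0$ and $f_1,\ldots,f_\tau$ are algebraically independent over $\Qbar(z)$, some $E_i$ is nonzero. By Theorem~\ref{theo:Nishioka}, its order is $O(ND^{m+1})$, hence at most $M$ for large $D$. This proves \ref{E1}.

Property \ref{E2} follows from \eqref{eq:heightP} and from Lemma~\ref{lem:products}, applied to products of $D$ entries of $F$.

Choose $r_1<r_2<1$ such that $|x|\leq r_1$ on $\Omega$. By \eqref{eq:heightP}, Step~1 and Lemma~\ref{lem:products}, the series $G_{l,\nu}$ are bounded by $e^{O(N)}$ on $|x|\leq r_2$. Using \eqref{eq:conditions} and the Schwarz lemma, we get
$$
|G_{l,\nu}(x)|\leq(r_1/r_2)^Ue^{O(N)}\qquad(x\in\Omega).
$$
Inserting this in \eqref{eq:G} and \eqref{eq:rotation}, and using \eqref{eq:crude}, we obtain the same bound for $|E(x,\zeta h(x))|$. As $N=o(U)$, this proves \ref{E3}.

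Finally, assume that $h$ has the form described in \ref{E4}. Then \eqref{eq:G}, and \eqref{eq:rotation} at $y=h$, are identities between power series in $s=x^{1/a}$. Each $G_{l,\nu}$ has order at least $U$ in $s$. The nonzero series $\Xi$ and $(q_k(\zeta h)q_k(h))^D$ have order $O(N)$. Hence $E(s^a,\zeta\gamma s^b)$ has order at least $U-O(N)\geq U/2$. This proves \ref{E4} and completes the proof of Proposition~\ref{prop:aux}.\qed

\section{Proof of Theorem~\ref{theo:main}}\label{sec:proof}

We keep the notation of Section~\ref{sec:aux} and derive a contradiction. The argument depends on the positive function
$$
\varrho(x)=\frac{\log|h(x)|}{\log|x|}\qquad(x\in\Omega).
$$
If $\varrho$ is constant, then $h/x^\varrho$ has constant modulus $1$, for any branch of $x^\varrho$. In that case $h=\gamma x^\varrho$ with $|\gamma|=1$. We therefore distinguish three cases.

\subsection{First case: $\varrho$ is not constant}

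Then $\varrho$ takes some rational value $b/a$, with $a$ and $b$ positive and coprime. The holomorphic function $h^a/x^b$ is not constant and takes a value of modulus $1$. By the open mapping theorem, its image contains an arc $I$ of the unit circle.

Choose $a',b'\in\Z$ with $aa'+bb'=1$, and consider the change of coordinates
$$
u=y^ax^{-b},\quad w=x^{a'}y^{b'},\qquad\text{that is,}\qquad x=w^au^{-b'},\quad y=w^bu^{a'} .
$$
For $|u|=1$ and $|w|<1$, we have $E=\sum_{n\geq0}\varepsilon_n(u)w^n$. Here $\varepsilon_n$ is a Laurent polynomial whose coefficients are the $e_{i,j}$ with $ai+bj=n$. Let $n_0$ be the least index such that $\varepsilon_{n_0}\neq0$. By \ref{E1}, we have $n_0=O(M)$.

Fix $u$ with $|u|=1$, and set $\rho=1-1/M$. The function
$$
g(w)=w^{-n_0}E(w^au^{-b'},w^bu^{a'})
$$
is holomorphic on $\DD$, and $g(0)=\varepsilon_{n_0}(u)$. Since $\rho^{-n_0}=O(1)$, property \ref{E2} gives
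\begin{equation}\label{eq:supg}
\max_{|w|=\rho}|g(w)|\leq e^{O(D\log D)} .
\end{equation}
All the estimates below are uniform in $u$.

\vskip5pt\noindent{\bf Approximate zeros of $g$.}
The map $\zeta\mapsto\zeta^a$ sends $\mu_L$ onto a subgroup of index at most $a$, and all its fibres have the same cardinality. Hence, for large $D$, the set
$$
Z=\{\zeta\in\mu_L\ :\ u\zeta^{-a}\in I\}
$$
has at least $c_1L$ elements. For $\zeta\in Z$, choose $x_\zeta\in\Omega$ such that $h(x_\zeta)^a/x_\zeta^b=u\zeta^{-a}$. The point $(x_\zeta,\zeta h(x_\zeta))$ then has new coordinates $(u,w_\zeta)$ for some $w_\zeta$. The modulus $|w_\zeta|=|x_\zeta|^{1/a}$ lies in a fixed compact subinterval of $(0,1)$. By \ref{E3},
\begin{equation}\label{eq:smallg}
|g(w_\zeta)|\leq e^{-cU+O(M)} .
\end{equation}

These points are well separated. Indeed, for $\zeta,\zeta'\in Z$, the formulas for $x$ and $y$ give
$$
|x_\zeta-x_{\zeta'}|\leq a|w_\zeta-w_{\zeta'}|,\qquad
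|\zeta h(x_\zeta)-\zeta'h(x_{\zeta'})|\leq b|w_\zeta-w_{\zeta'}| .
$$
On $\Omega$, the function $h$ is Lipschitz and bounded away from $0$. It follows that $|\zeta-\zeta'|\ll|w_\zeta-w_{\zeta'}|$, whence
\begin{equation}\label{eq:separation}
|w_\zeta-w_{\zeta'}|\gg1/L\qquad(\zeta\neq\zeta').
\end{equation}

\vskip5pt\noindent{\bf A Schwarz lemma.}
Consider the Blaschke product
$$
\Pi(w)=\prod_{\zeta\in Z}\frac{\rho\,(w-w_\zeta)}{\rho^2-\overline{w_\zeta}\,w} .
$$
It has modulus $1$ on $|w|=\rho$, and $|\Pi(0)|\leq e^{-c_2L}$ for large $D$. By \eqref{eq:separation}, its zeros are simple and $|\Pi'(w_\zeta)|\geq e^{-O(L\log L)}$. The residue theorem gives
$$
\frac{g(0)}{\Pi(0)}=\frac1{2\pi i}\int_{|w|=\rho}\frac{g(w)}{w\,\Pi(w)}\,dw-\sum_{\zeta\in Z}\frac{g(w_\zeta)}{w_\zeta\,\Pi'(w_\zeta)} .
$$
The integral is bounded by means of \eqref{eq:supg}. By \eqref{eq:smallg}, the sum is at most $1$ in modulus for large $D$, because $M$ and $L\log L$ are both $o(U)$. As $D\log D=o(L)$, we conclude that
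$$
|\varepsilon_{n_0}(u)|\leq e^{-c_2L+O(D\log D)}\leq e^{-c_3L} .
$$

\vskip5pt\noindent{\bf Conclusion.}
This bound holds on the whole circle $|u|=1$. So every coefficient of $\varepsilon_{n_0}$ has modulus at most $e^{-c_3L}$. One of these coefficients is nonzero. It is of the form $e_{i,j}$ with $i+j\leq n_0\leq U$, so by \ref{E2} and \eqref{eq:Liouville} its modulus is at least $e^{-O(D\log D)}$. Since $L\geq D^{3/2}$, this is absurd for large $D$.

\subsection{Second case: $h=\gamma x^\varrho$, with $\varrho$ irrational or $\gamma$ transcendental}

By \eqref{eq:defect}, the functions $h,f_1(h),\ldots,f_\tau(h)$ satisfy a nontrivial polynomial relation with coefficients in $\A$. Let us replace $h$ by $y$ in this relation and multiply by a power of $F_0(y)$. We obtain a series
$$
\Theta=\sum\theta_{i,j}x^iy^j\in\Qbar[[x,y]]
$$
that converges on $\DD^2$ and vanishes on the graph of $h$. It is nonzero, because $y,f_1(y),\ldots,f_\tau(y)$ are algebraically independent over $\Qbar$.

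By analytic continuation, $\Theta(e^\xi,\gamma e^{\varrho\xi})=0$ on the half-plane $\operatorname{Re}\xi<0$. Let $\lambda$ be the least value of $i+\varrho j$ on the support of $\Theta$. Dividing by $e^{\lambda\xi}$ and letting $\xi\to-\infty$ along the real axis, we find
$$
\sum_{i+\varrho j=\lambda}\theta_{i,j}\gamma^j=0 .
$$
If $\varrho$ is irrational, this sum consists of a single nonzero term. If $\gamma$ is transcendental, it is the value at $\gamma$ of a nonzero polynomial with algebraic coefficients. Both situations are impossible.

\subsection{Third case: $h=\gamma(x^{1/a})^b$, with $\gamma$ algebraic}

Since $h$ is not monomial, $\gamma$ is not a root of unity. By Kronecker's theorem, its logarithmic Weil height $\operatorname{ht}(\gamma)$ is positive.

Let $n_0$ be the least value of $ai+bj$ on the support of $E$, and set
$$
\pi(Y)=\sum_{ai+bj=n_0}e_{i,j}Y^j\neq0 .
$$
By \ref{E1}, we have $n_0=O(M)$, so $n_0<U/2$ for large $D$. The coefficient of $s^{n_0}$ in $E(s^a,\zeta\gamma s^b)$ is $\pi(\zeta\gamma)$. By \ref{E4}, the polynomial $\pi$ therefore vanishes at the $L$ distinct points $\zeta\gamma$, each of which has height $\operatorname{ht}(\gamma)$.

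On the other hand, the sum of the heights of the roots of $\pi$ is at most $\operatorname{ht}(\pi)+\log(1+\deg\pi)$, where $\operatorname{ht}(\pi)$ is the projective height of its vector of coefficients. This follows from Gauss's lemma and Landau's inequality; see \cite[Section~1.6]{BG06}. Using \ref{E2}, we get
$$
L\operatorname{ht}(\gamma)\ll D\log D,
$$
which is false for large $D$. The proof of Theorem~\ref{theo:main} is complete.\qed

\section{Proofs of Theorems~\ref{theo:derivatives} and~\ref{theo:AS} and of the corollaries}\label{sec:consequences}

\subsection{Proof of Theorem~\ref{theo:derivatives}}

Set $u_{i,j}=f_i^{(j)}(h)$. For a field $\K$ of meromorphic functions on $\Omega$, write
$$
v_r(\K)=\trdeg_\K\K(h,\ u_{i,j}\ :\ 1\leq i\leq t,\ 0\leq j\leq r).
$$
The point is that a failure of the inequality gets worse with each differentiation, so that it eventually outweighs any finite number of constants. To see this we use Lie derivatives of differentials, as in \cite{Ax71}.

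\begin{lem}\label{lem:prolongation}
Assume that $\K$ is stable under $d/dx$ and that $v_{r_0}(\K)<t(r_0+1)$ for some $r_0$. Then $v_r(\K)\leq t(r+1)-(r-r_0)$ for all $r\geq r_0$.
\end{lem}

\begin{proof}
Let $\mathscr L$ be the field of all meromorphic functions on $\Omega$, and let $\mathscr D$ be the $\mathscr L$-vector space of K\"ahler differentials of $\mathscr L$ over $\K$. Since the characteristic is zero, $v_r(\K)$ is the dimension of the span of $dh$ and the $du_{i,j}$ with $j\leq r$. This space is also spanned by $dh$ and the forms
$$
\omega_{i,j}=du_{i,j}-u_{i,j+1}\,dh\qquad(j\leq r).
$$
Since $\K$ is stable under $d/dx$, there is an additive map $\partial:\mathscr D\to\mathscr D$ such that $\partial(g_1\,dg_2)=g_1'\,dg_2+g_1\,d(g_2')$. Using $u_{i,j}'=h'u_{i,j+1}$, we find
$$
\partial\omega_{i,j}=h'\,\omega_{i,j+1}.
$$

By assumption, the $t(r_0+1)$ forms $\omega_{i,j}$ with $j\leq r_0$ satisfy a nontrivial linear relation. Let $j_0\leq r_0$ be the largest second index occurring in it. As $h'\neq0$, repeated application of $\partial$ produces relations whose largest second indices are $j_0+1,\ldots,r$. These $r-j_0+1$ relations are linearly independent. So the $\omega_{i,j}$ with $j\leq r$ span a space of dimension at most $t(r+1)-(r-r_0+1)$, and $dh$ adds at most $1$.
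\end{proof}

Suppose now that $v_{r_0}(\C\F)<t(r_0+1)$ for some $r_0$. This inequality is witnessed by finitely many polynomial relations. Hence $v_{r_0}(k_0\F)<t(r_0+1)$ for some finitely generated extension $k_0\subset\C$ of $\Qbar$. The field $k_0\F$ is stable under $d/dx$, and Lemma~\ref{lem:prolongation} gives
$$
v_r(\F)\leq v_r(k_0\F)+\trdeg_{\Qbar}k_0\leq t(r+1)-(r-r_0)+\trdeg_{\Qbar}k_0 .
$$
However, the $f_i^{(j)}$ with $j\leq r$ are algebraically independent $p$-Mahler functions. So Theorem~\ref{theo:main} gives $v_r(\F)\geq t(r+1)$. This is a contradiction for large $r$.\qed

\subsection{Proof of Theorem~\ref{theo:AS}}

For each $i$, let $\mathcal J_i$ be the family consisting of $x_i$ and the $f_{i,l}^{(j)}(x_i)$ with $j\leq r$. Its $1+(r+1)t_i$ members are algebraically independent over $\C$. Moreover, families $\mathcal J_i$ attached to functions $x_i$ with linearly independent differentials are algebraically independent of one another. This settles the case of rank $n$. We assume from now on that the rank is $n-1$, so that $n\geq2$.

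\vskip5pt\noindent{\bf Case $n=2$.}
Near a general point, we have $x_1=h(x_2)$ for some germ $h$, which is not monomial. Take $x=x_2$. By Lemma~\ref{lem:quotient}, the family $\mathcal J_2$ lies in $\F$. By Theorem~\ref{theo:derivatives}, the family $\mathcal J_1$ has transcendence degree at least $(r+1)t_1$ over $\C\F$. The total is thus at least
$$
\sigma=(r+1)(t_1+t_2)+1 .
$$

\vskip5pt\noindent{\bf Case $n\geq3$.}
We renumber the functions and work near a general point. We may then assume that $x_2,\ldots,x_n$ range independently over small discs. We may also assume that $x_1=h(x_2,x')$, where $x'=(x_3,\ldots,x_n)$ and $\partial h/\partial x_2\neq0$, and that none of our functions has a pole.

The families $\mathcal J_3,\ldots,\mathcal J_n$ generate a field $\K'$ of functions of $x'$, of transcendence degree $n-2+(r+1)(t_3+\cdots+t_n)$ over $\C$. It suffices to show that $\mathcal J_1\cup\mathcal J_2$ has transcendence degree at least $\sigma$ over $\K'$.

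Suppose not. Then any $\sigma$ members of $\mathcal J_1\cup\mathcal J_2$ satisfy a nontrivial polynomial relation whose coefficients are holomorphic functions of $x'$. These finitely many relations remain nontrivial when $x'$ is fixed outside a proper analytic subset. For each such value of $x'$, the case $n=2$ shows that $h(\cdot,x')^a=x_2^b$ for some positive integers $a,b$. By Baire's theorem, one pair $(a,b)$ works for all $x'$ in a nonempty open set. Hence $x_1^a=x_2^b$ identically, contrary to the assumption.\qed

\subsection{Proof of Corollary~\ref{coro:composition}}

By \cite{ADH21}, Theorem~\ref{theo:derivatives} applies to the single function $f$. So, for any germ $h$ that is not monomial, $h$ and the $f^{(j)}(h)$ with $j\geq0$ generate an extension of $\C\F$ of infinite transcendence degree. By the chain rule, this extension lies in the differential field generated over $\C\F$ by $h$ and $f\circ h$. These two functions therefore cannot both be differentially algebraic over $\C\F$, which proves (i).

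For (ii), take for $h$ the compositional inverse of $f$. It is not monomial, because $f$ is transcendental. Since $f\circ h=x$ belongs to $\F$, the germ $h$ must be differentially transcendental over $\C\F$.\qed

\subsection{Proof of Corollary~\ref{coro:values}}

Write $f=(f_1,\ldots,f_t)$ and $g=(g_1,\ldots,g_{t'})$. For each closed subvariety $V$ of $\mathbb A^{t+t'+2}$ over $\Qbar$ of dimension at most $t+t'$, consider the analytic set
$$
W_V=\{(x,y)\ :\ (x,y,g(x),f(y))\in V\},
$$
taken in the complement of the poles in $\DD^2$. Let $\Sigma$ consist of:
\begin{itemize}
\item the zeros and poles in $\DD$ of the nonzero elements of $\Qbar[z,f]$ and of $\Qbar[z,g]$;
\item the coordinates of the isolated points of all the sets $W_V$.
\end{itemize}
This set is countable.

Suppose that the inequality fails for some multiplicatively independent $\alpha,\beta\notin\Sigma$. Then $(\alpha,\beta)$ is a nonisolated point of some $W_V$. So it lies on an irreducible germ of analytic curve contained in $W_V$. On this curve, the functions $x,y,g(x),f(y)$ have transcendence degree at most $t+t'$ over $\Qbar$.

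Assume that $x$ is constant on the curve. Then $y$ and the $f_i(y)$ are algebraically independent over $\C$. As $\alpha\notin\Sigma$, the numbers $\alpha$ and $g_i(\alpha)$ are algebraically independent over $\Qbar$. The transcendence degree would be $t+t'+2$, which is too large. For the same reason, $y$ is not constant.

Near a general point, the curve is therefore the graph of a germ $h$. This germ is not monomial, since $\alpha$ and $\beta$ are multiplicatively independent. The $t'+1$ algebraically independent functions $x,g_1(x),\ldots,g_{t'}(x)$ lie in $\F$. By Theorem~\ref{theo:main}, the transcendence degree is at least $(t'+1)+t$, a contradiction.\qed

\section{Final remarks about the main theorems}\label{sec:final}

\subsection{Sharpness}

Let $t\geq1$. We can choose $\kappa\in\Qbar$ and a germ $h$ such that $f_1(h)=x+\kappa$. This germ is not monomial, since $f_1$ is transcendental, and equality holds in Theorem~\ref{theo:main}.

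Monomial germs do have to be excluded. Indeed, let $h=\gamma s^b$ with $s^a=x$ and $\gamma$ a root of unity. For any moderate series $G$, the elementary symmetric functions of the series $G(\gamma(\zeta s)^b)$, for $\zeta\in\mu_a$, are moderate series in $x$. Hence $h$ and all the $f_i(h)$ are algebraic over $\F$.

\subsection{What is not proved}

We expect Theorem~\ref{theo:AS} to hold without the assumption on the rank. The argument of Section~\ref{sec:proof} counts zeros along the fibres of a projection, and this requires the locus described by the arguments to be a hypersurface. A curve in $\DD^3$ would call for a new idea.

Two further questions are left open. We have not shown that Theorem~\ref{theo:main} remains true over $\C\F$ for families that are algebraically independent but differentially dependent. Also, although $\F$ contains the Mahler functions of all bases, the functions evaluated at $h$ are required to share a base, because the rotations of Section~\ref{sec:aux} must act on all of them.

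\end{document}
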